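\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{assumptions}[thm]{Assumptions}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathbb H_L}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\I}{\mathcal I}
\newcommand{\W}{\mathcal W}
\newcommand{\PP}{\mathcal P}
\newcommand{\Prig}{\mathcal P_{\rm rig}}
\newcommand{\B}{\mathsf B}
\newcommand{\ee}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\avr}{\frac1\ell\int_\ell^{2\ell}}
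\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title{Collective diffusion in a suspension of Brownian spheres\\ with Stokes interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Brownian rigid spheres in a three-dimensional Stokes fluid, coupled by the exact many-body mobility matrix and by a steric repulsion. At a small, fixed activity we prove that the equilibrium density fluctuations converge in the diffusive scaling to an Ornstein--Uhlenbeck process. Its diffusion coefficient satisfies the generalized Stokes--Einstein relation: it is the long-time sedimentation coefficient divided by the compressibility. The system is of non-gradient type, and its mobility has a non-integrable tail. The proof combines a variational description by measure preserving stationary flows, a Sobolev inequality for martingales of velocity fields, and a reflection symmetry of the shear stress.
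\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the large scale diffusion of a colloidal suspension. Rigid spheres of radius $a$ are immersed in a Stokes fluid which fills the torus $\T_L=(\R/L\Z)^3$, and their number is of order $L^3$. When viscosity and temperature are equal to one, the vector $X_t$ of their centres solves
\begin{equation}\label{eq:SDE}
\mathrm dX_t=\big(-M\nabla H+\Div M\big)(X_t)\dd t+\sqrt{2M(X_t)}\dd\beta_t .
\end{equation}
Here $\beta$ is a Brownian motion, $H$ is the energy of a repulsive pair potential, and $M$ is the mobility matrix. The latter maps the forces applied to the spheres to their velocities, and it is found by solving the Stokes equations with no-slip conditions on all the spheres at once. Equation \eqref{eq:SDE} is the standard model of colloid physics, see \cite{EM,BB}.

Extending an argument of Einstein, Batchelor \cite{Bat76} predicted that a slow modulation of the density relaxes according to the heat equation with coefficient
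\begin{equation}\label{eq:GSE}
D=\frac{\sigma}{\chi},
\end{equation}
where $\chi$ is the compressibility and $\sigma$ is the flux of particles produced by a weak uniform force. At long times $\sigma$ contains a memory term, because the force distorts the arrangement of the spheres; a formal theory of this term is given in \cite{SC}. Our goal is to derive \eqref{eq:GSE} from \eqref{eq:SDE}. At a small activity which does not depend on $L$, we show that $\sigma$ exists and is given both by a variational formula and by a Green--Kubo formula (Theorem \ref{thm:sigma}). We then show that the stationary density field converges to the Ornstein--Uhlenbeck process with coefficient \eqref{eq:GSE} (Theorem \ref{thm:OU}).\\

The closest earlier result is due to Spohn \cite{Spohn}, who proved the convergence of the equilibrium fluctuations at small activity when the fluid is ignored, that is, when $M$ is the identity. In that case the internal forces cancel in the total current, the system is of gradient type, and $\sigma$ is just the density. The cancellation is lost for the true mobility. Non-gradient systems have been studied by two methods:
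\begin{itemize}
\item the analysis of closed forms of Varadhan \cite{Var} and Quastel \cite{Qua}, which was extended to mixing Gibbs measures in \cite{VY} and gives the equilibrium fluctuations of lattice models \cite{Lu,Chang,Fun};
\item quantitative homogenization, developed for continuous particle systems by Giunti, Gu and Mourrat \cite{GGM} and applied to their two-point functions by Gu, Mourrat and Nitzschner \cite{GMN}.
\end{itemize}
In all these works the dynamics is local. In particular, \cite{GGM,GMN} assume a Poisson equilibrium and a mobility which is diagonal, uniformly elliptic and of finite range.

On the side of fluid mechanics, Duerinckx and Gloria \cite{DG22,DG26} have defined the mean settling speed at fixed density and justified its dilute expansion \cite{Bat72}. These results concern the instantaneous velocities of a given random configuration. Time evolutions have been derived in limits of vanishing volume fraction, see for example \cite{Hofer}, and Brownian rotations are considered in \cite{HLM}. A formal derivation of Fick's law for particles without direct interactions is in \cite{DV}. We know of no previous proof of a diffusive limit for the density of \eqref{eq:SDE} at fixed volume fraction.\\

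The difficulty is the long range of $M$. Its entries decay like the inverse of the distance, and its operator norm is of order $L^2$. Moreover, as observed by Caflisch and Luke \cite{CL}, the velocity of a settling sphere has a variance of order $L$. The usual proofs pair a square integrable current with a square integrable closed form, and here the current is not square integrable.

We therefore work with the gradient of the fluid velocity. In these terms $\sigma$ is the squared norm of the projection of gravity on a space $\W$ of stationary incompressible flows which preserve the Gibbs measure. The main step, Proposition \ref{prop:main}, says that a slowly varying function which is orthogonal to the density does no work on $\W$. To prove it we localize by a conditional expectation, as in \cite{Var}, and we average over the position of the boundary, as in \cite{GGM}. Written directly, the boundary terms contain the divergent velocity. After an exact cancellation only two of them remain. The first contains the martingale increments of the velocity, and these are bounded by the three-dimensional Sobolev inequality. The second contains the shear stress of the particles, and we control it by reflecting a random cluster, in the manner of the algorithm of Dress and Krauth \cite{DK}. No spectral gap estimate for \eqref{eq:SDE} is needed.

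\section{Notation and preliminary results}

The following hypotheses hold throughout the paper.

\begin{assumptions}\label{hyp}
The radius satisfies $0<a<1/2$. The Boltzmann factor $w=\ee^{-V}$ of the pair potential belongs to $C^\infty(\R^3;[0,1])$, is radial, and is nondecreasing in $|x|$. It vanishes exactly for $|x|\le1$, and it equals $1$ for $|x|\ge R$. The activity satisfies $0<z\le z_0$, where $z_0=z_0(w)>0$ is small enough.
\end{assumptions}

Since $w\ge0$ has bounded second derivatives, $|\nabla w|^2\le Cw$. In the radial variable this gives $|V'|^{5/2}w\le Cw'w^{-3/4}$, and hence
\begin{equation}\label{eq:moment}
\int_{\R^3}|\nabla V|^{5/2}w\dd x<\infty .
\end{equation}
Constants $C,c>0$ do not depend on $L$, which is always large. We write $\B_m(y)$ for the open ball of centre $y$ and radius $m$, $\B_m=\B_m(0)$, and $Q_r=\{|x|_\infty\le r\}$. We identify $\T_L$ with $Q_{L/2}$. The products $\cdot$ and $:$ of complex vectors and matrices are bilinear.

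\subsection*{Gibbs measures}

A configuration $\omega$ is a set of points with mutual distances larger than $1$, so a bounded set contains a bounded number of points. Let $N(A)$ be the number of points in $A$, and let $\F_A$ be the $\sigma$-algebra generated by $\omega\cap A$. A function \emph{depends on $A$} if it is $\F_A$-measurable, and it is \emph{local} if it depends on a bounded set. We put $\tau_yf(\omega)=f(\omega-y)$ and $H(\omega)=\sum_{\{x,x'\}\subset\omega}V(x-x')$.

Given a function $0\le\zeta\le z$, let $\mu^\zeta$ be the measure with density proportional to $\ee^{-H}$ with respect to the Poisson process of intensity $\zeta$. Conditionally on $\F_A$, the points outside $A$ again have such a law, with activity $\zeta\one_{A^c}\prod_{x\in\omega\cap A}w(\cdot-x)$. We use the Georgii--Nguyen--Zessin formula
\begin{equation}\label{eq:GNZ}
\E^\zeta\sum_{x\in\omega}\Phi(x,\omega\setminus x)=\E^\zeta\int\lambda(x,\omega)\Phi(x,\omega)\dd x,\qquad
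\lambda(x,\omega)=\zeta(x)\prod_{x'\in\omega}w(x-x').
\end{equation}
As $\lambda\le z$, it implies $\mu^\zeta(N(A)\ge n)\le(z|A|)^n/n!\le z^n\ee^{|A|}$.

\begin{thm}[{\cite[Theorem 2]{MP}}]\label{thm:SSM}
If $z_0\int(1-w)<1$, there are $C,c>0$ with the following property. If two activities on $\R^3$, bounded by $z_0$, agree within distance $s$ of a bounded set $A$, then the corresponding laws of $\omega\cap A$ are at total variation distance at most $C|A|\ee^{-cs}$.
\end{thm}

By conditioning on the outside of a cube, the same holds on $\T_L$ for sets $A$ contained in a cube of side $L/2$. It also holds, with $s=L/12$, when we compare activities on $\T_L$ and on $\R^3$ which agree on $Q_{L/3}$, and $A\subset Q_{L/4}$.

We denote by $\mu_L$ the Gibbs measure on $\T_L$ with activity $z$, by $\E$ its expectation, and by $\|\cdot\|$ the norm of $L^2(\mu_L)$. The infinite volume measure $\mu$, with expectation $\E_\mu$, is unique, mixing and invariant under all isometries. The densities of $\mu_L$ and $\mu$ are $\rho_L$ and $\rho$.

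\begin{lemma}\label{lem:mix}
The following statements hold; i) and ii) are uniform in $\zeta\le z$.
\begin{itemize}
\item[i)] If $f$ depends on a set $A$ as above and $f'$ depends on the points at distance at least $s$ from $A$, then $|\Cov^\zeta(f,f')|\le C|A|\ee^{-cs}\|f\|_\infty\E^\zeta|f'|$.
\item[ii)] If $m\ge1$, $Z_y$ depends on $\B_m(y)$, and $\E^\zeta[|Z_y|^2\,|\,\F_{\B_m(y)^c}]\le\gamma^2$ for all $y$, then
\[\Var^\zeta\Big(\int b(y)Z_y\dd y\Big)\le Cm^6\gamma^2\int|b|^2 .\]
\item[iii)] The truncated pair correlations of $\mu_L$ and $\mu$ are bounded by $Cz^2\ee^{-c|x|}$. Thus $\Var(\sum_{x\in\omega}b(x))\le C\int|b|^2$, and for $k=2\pi p/L$ with $p\in\Z^3$ fixed, $L^{-3}\Var(\sum_{x\in\omega}\ee^{\ii k\cdot x})$ tends to a limit $\chi=z+O(z^2)>0$ independent of $p$.
\item[iv)] On $\F_{Q_{L/4}}$ the density $\varrho_L=\mathrm d\mu/\mathrm d\mu_L$ satisfies $\|\varrho_L-1\|_\infty\to0$.
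\end{itemize}
\end{lemma}
\begin{proof}
For i), condition on the distant points and apply Theorem \ref{thm:SSM}. For ii), if $|y-y'|\ge2m+R+s$ we may replace $Z_y$ in $\Cov^\zeta(Z_y,Z_{y'})$ by its conditional expectation given $\F_{\B_m(y)^c}$. This function is bounded by $\gamma$ and depends on $\B_{m+R}(y)$. So i) gives $\int|\Cov^\zeta(Z_y,Z_{y'})|\dd y'\le Cm^6\gamma^2$, and we apply Schur's test. (For $m>L/8$ the last bound is trivial.) By \eqref{eq:GNZ} the first two correlation functions are $\E\lambda(0,\omega)=z+O(z^2)$ and $w(x)\E[\lambda(0,\omega)\lambda(x,\omega)]$, so iii) follows from i) and Theorem \ref{thm:SSM}.

For iv), let $\Lambda=Q_{L/4}$ and $\zeta=z\one_{\Lambda^c}$. In either space the law of $\omega'=\omega\cap\Lambda$ has a density with respect to $\mu^{z\one_\Lambda}$ which is proportional to $\Theta=\E^\zeta\prod_yq(y)$, where $q(y)=\prod_{x\in\omega'}w(y-x)$. Differentiating along $q_t=1-t(1-q)$ we find
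\[\log\Theta=-\int_0^1\!\!\int\zeta(y)(1-q(y))\,\E^{\zeta q_t}\Big[\prod_xw(y-x)\Big]\dd y\dd t .\]
Only points $y$ within distance $R$ of $\Lambda$ contribute. By Theorem \ref{thm:SSM} the two values of $\log\Theta$ differ by $O(L^3\ee^{-cL})$, uniformly in $\omega'$.
\end{proof}

A family of functions $f_y$ is \emph{uniformly quasi-local} if $|f_y|\le C$ and, for each $m\ge1$, $f_y$ is within $C\ee^{-cm}$ in the supremum norm of a function which depends on $\B_m(y)$. Products preserve this property. If the $f_y$ are uniformly bounded and depend on $\B_{m_0}(y)$, then by Theorem \ref{thm:SSM} the functions $\E[f_y|\F_A]$ are uniformly quasi-local, also uniformly in $A$.

\subsection*{The mobility matrix}

Let $\HH$ be the space of divergence free $H^1$ fields on $\T_L$ with mean zero, with the norm $\|\nabla v\|_{L^2}$. We call $v\in\HH$ \emph{admissible} for $\omega$ if it is a rigid motion on each ball $\B_a(x)$, $x\in\omega$. Forces $F=(F_x)_{x\in\omega}$ generate the unique admissible field $u_F$ such that
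\[\int\nabla u_F:\nabla v=\sum_{x\in\omega}F_x\cdot v(x)\qquad\text{for every admissible }v .\]
This is the weak form of the Stokes problem for torque free spheres, in the frame where the total volume flux vanishes. The mobility is defined by $(MF)_x=u_F(x)$. Thus $F\cdot M\overline{F'}=\int\nabla u_F:\nabla\overline{u_{F'}}$. The matrix $M$ is smooth in the positions as long as the balls $\B_a(x)$ do not touch.

Fix a smooth radial probability density $\eta$ with support in $\B_a$, and write $v^\eta=\eta*v$. An admissible field satisfies $v(x)=v^\eta(x)$ for $x\in\omega$. We say that a matrix field $T$ \emph{represents} $F$ if
\[\sum_{x\in\omega}F_x\cdot v^\eta(x)=\int T:\nabla v\qquad\text{for every }v\in\HH .\]
In this case $F\cdot M\overline F\le\int|T|^2$.

We recall Bogovskii's theorem \cite[Theorem III.3.1]{Galdi}: on a bounded Lipschitz domain there is a linear right inverse of the divergence from mean zero $L^2$ functions to $H^1_0$, and its norm is invariant under dilations. The next construction is standard in the theory of suspensions, see e.g. \cite{DG22}.

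\begin{lemma}\label{lem:rigid}
There is a linear map $\mathsf R$, acting separately in each ball $\B_{1/2}(x)$, $x\in\omega$, such that for divergence free $v$ the field $\mathsf Rv$ is divergence free, is rigid on $\B_a(x)$, satisfies $\mathsf Rv(x)=v^\eta(x)$, and
\begin{equation}\label{eq:rigid}
\mathsf Rv-v\in H^1_0(\B_{1/2}(x)),\qquad \|\nabla(\mathsf Rv-v)\|_{L^2(\B_{1/2}(x))}\le C\|\nabla v+\nabla v^T\|_{L^2(\B_a(x))}.
\end{equation}
Moreover $F\cdot M\overline F\ge c\sum_x|F_x|^2$, and $F$ is represented by a field $T$, depending linearly and covariantly on $F$, with $\int|T|^2\le CF\cdot M\overline F$.
\end{lemma}
\begin{proof}
Let $Pv$ be the projection of $v$ on the rigid motions in $L^2(\eta(\cdot-x))$. Extend $Pv-v$ from $\B_a(x)$ to a divergence free field in $H^1_0(\B_{1/2}(x))$ by a cut-off and Bogovskii's theorem, and add it to $v$. Korn's inequality gives \eqref{eq:rigid}. A compactly supported divergence free field has mean zero, so $\mathsf R$ maps $\HH$ to admissible fields. The lower bound on $M$ follows by testing with fields supported in the balls $\B_{1/2}(x)$ and equal to $\overline{F_x}$ on $\B_a(x)$. Finally $|\sum_xF_x\cdot v^\eta(x)|=|\int\nabla u_F:\nabla\mathsf Rv|\le C(F\cdot M\overline F)^{1/2}\|\nabla v\|_{L^2}$, and we take for $T$ the gradient of the Riesz representative.
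\end{proof}

\subsection*{Stationary fields and local convergence}

We identify $W\in L^2(\mu;\mathbb C^{3\times3})$ with the stationary field $y\mapsto\tau_yW$, and put $\langle W,W'\rangle=\E_\mu[W:\overline{W'}]$. Let $\PP$ be the subspace of the fields with mean zero, trace zero and curl free rows. Let $\PP_0$ be the set of the $W=\nabla v(0)$ with $v=\curl\psi$, where $\psi=\phi*(\tau_\cdot f)$, $\phi\in C_c^\infty(\R^3)$, and $f$ is a bounded local vector function. Then $\PP_0$ is dense in $\PP$. Indeed, by ergodicity an element of $\PP$ has no spectral mass at frequency zero. After restriction to a compact set of nonzero frequencies it equals $\nabla\curl\psi$ for a stationary band limited $\psi$, and it remains to mollify $\psi$ and to approximate it by local functions.

We also need the closed subspace
\[\Prig=\{W\in\PP:\ W+W^T=0\text{ whenever }\omega\cap\B_a\ne\emptyset\}.\]
By \eqref{eq:rigid}, the elements $\nabla\mathsf Rv(0)$ with $\nabla v(0)\in\PP_0$ are dense in $\Prig$.

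A bounded sequence $U_L\in L^2(\mu_L)$ \emph{converges weakly} to $U\in L^2(\mu)$ if $\E[U_Lf]\to\E_\mu[Uf]$ for all bounded local $f$. It \emph{converges strongly} if the norms also converge. By Lemma \ref{lem:mix} iv), bounded sequences have weakly convergent subsequences and the norm is lower semicontinuous. A strongly convergent sequence is approximated in $L^2(\mu_L)$, uniformly for large $L$, by fixed bounded local functions. In particular the product of a weakly and a strongly convergent sequence passes to the limit.

From now on $k=2\pi p/L$, with $p\in\Z^3$ fixed. A function $g$ has \emph{momentum $k$} if $g(\omega+y)=\ee^{\ii k\cdot y}g(\omega)$, and forces have momentum $k$ if $F_{x+y}(\omega+y)=\ee^{\ii k\cdot y}F_x(\omega)$. For such forces
\[\nabla u_F(y)=\ee^{\ii k\cdot y}\tau_yU_L,\qquad\|U_L\|^2=L^{-3}\E[F\cdot M\overline F],\]
for some $U_L\in L^2(\mu_L)$, which we call the \emph{velocity gradient} of $F$. We say that $T_L\in L^2(\mu_L)$ represents $F$ when $y\mapsto\ee^{\ii k\cdot y}\tau_yT_L$ does.

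\section{Formulation of the problem}

\subsection{The particle system}

On $L^2(\mu_L)$ we consider the Dirichlet form
\[\mathcal E(f,g)=\E[\nabla f\cdot M\nabla\overline g],\qquad\mathcal E(f)=\mathcal E(f,f),\]
obtained by closure from the functions which, for each particle number $N$, are smooth and symmetric on $\T_L^N$. We call these functions smooth. Since $w(x)\le C(|x|-1)^2$, a cut-off at distance $\varepsilon$ from the set where two centres are at distance $1$ has energy $O(\varepsilon)$. This set is therefore polar, and the associated diffusion solves \eqref{eq:SDE} for all times. We write $\mathcal L$ for its generator and $P_t$ for its semigroup, and we always start it from $\mu_L$.

A \emph{test function} is a local function $h$ on the finite subsets of $\R^3$ such that $(x_1,\dots,x_n)\mapsto h(\{x_1,\dots,x_n\})$ is Lipschitz for each $n$. We set
\[\Gamma_{h,k}=\int_{\T_L}\ee^{\ii k\cdot y}\tau_yh\dd y,\qquad\Gamma_h=\Gamma_{h,0}.\]
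For a unit vector $e$, let $\be$ be the force equal to $e$ on every sphere. The \emph{sedimentation coefficient} is
\begin{equation}\label{eq:sigma}
\sigma=\inf_h\ \lim_{L\to\infty}\frac1{L^3}\E\big[(\be+\nabla\Gamma_h)\cdot M(\be+\nabla\Gamma_h)\big],
\end{equation}
where the infimum is over the real test functions. The choice $h=0$ gives the instantaneous settling flux, and the infimum accounts for the memory.

\subsection{Statement of the main results}

Our first result identifies \eqref{eq:sigma} with a dynamical quantity. Let $\Xi_t=\sum_je\cdot(X^j_t-X^j_0)$ be the total displacement, computed by lifting the paths to $\R^3$.

\begin{thm}\label{thm:sigma}
Under Assumptions \ref{hyp} the limit in \eqref{eq:sigma} exists, and $\sigma$ is positive, finite and independent of $e$. If $t_L\to\infty$ and $t_L=O(L^2)$, then
\[\lim_{L\to\infty}\frac{\E\,\Xi_{t_L}^2}{2t_LL^3}=\sigma .\]
\end{thm}

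The density fluctuation field $Y^L_t$ is the distribution with mean zero on $\T_1$ whose Fourier coefficients are
\[Y^L_t(p)=L^{-3/2}\sum_j\exp\big(2\pi\ii\,p\cdot X^j_{L^2t}/L\big),\qquad p\in\Z^3\setminus\{0\}.\]

\begin{thm}\label{thm:OU}
Let Assumptions \ref{hyp} hold and let $D=\sigma/\chi$. For every $p\ne0$ and $t\ge0$,
\begin{equation}\label{eq:ISF}
\lim_{L\to\infty}\E\big[Y^L_t(p)\overline{Y^L_0(p)}\big]=\chi\,\ee^{-4\pi^2D|p|^2t}.
\end{equation}
Furthermore, for all $t_1>0$ and $s>5/2$, the process $Y^L$ converges in law in $C([0,t_1];H^{-s}(\T_1))$ to the stationary solution with mean zero of
\[\partial_tY=D\Delta Y+\sqrt{2\sigma}\,\Div\dot{\mathcal B},\]
where $\dot{\mathcal B}$ is a vector valued space-time white noise.
\end{thm}

The left-hand side of \eqref{eq:ISF} is the intermediate scattering function measured in light scattering experiments. At vanishing density we recover Einstein's value.

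\begin{prop}\label{prop:dilute}
As $z\to0$, the coefficient $D$ tends to $1/(6\pi a)$.
\end{prop}

\section{Variational formulation in terms of stationary flows}\label{sec:var}

Here we rewrite \eqref{eq:sigma} as a projection in $\Prig$. We first represent the two kinds of forces which appear in it.

Let $\be_k$ be the force $e\,\ee^{\ii k\cdot x}$ on the sphere at $x$, where $e=p/|p|$ if $p\ne0$. Its average $\rho_Le\,\ee^{\ii k\cdot x}$ is a gradient or a constant, so it does no work on $\HH$. Hence $\be_k$ is represented by
\[S^e_L=e\otimes\int_{\T_L}K_L(-y)\,\ee^{\ii k\cdot y}\Big(\sum_{x\in\omega}\delta_x-\rho_L\Big)(\mathrm dy),\qquad K_L=\nabla(-\Delta)^{-1}\eta .\]
The kernels $K_L$ are bounded by $C(1+|y|)^{-2}$ and converge pointwise to the kernel on $\R^3$. By Lemma \ref{lem:mix} iii), $\|S^e_L\|$ is bounded uniformly in $L$ and $k$. For fixed $p$, $S_L^e$ converges strongly to the element $S^e\in L^2(\mu)$ given by the same formula on $\R^3$ with $k=0$.

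For a test function $h$ we put
\[\tilde S^h(y,\omega)=\sum_{x\in\omega}\nabla_xh\otimes x\int_0^1\eta(y-sx)\dd s,\qquad S^h(\omega)=\int\tilde S^h(y,\omega+y)\dd y .\]
The function $S^h$ is bounded and local, and for every $H^1$ field $v$
\begin{equation}\label{eq:Sh}
\sum_{x\in\omega}\nabla_xh\cdot\big(v^\eta(x)-v^\eta(0)\big)=\int\tilde S^h(y):\nabla v(y)\dd y .
\end{equation}
Since $\sum_x\nabla_x\tau_yh=-\nabla_y\tau_yh$ is a gradient in $y$, it follows that $S^h$ represents $\nabla\Gamma_h$.

\begin{dfn}
The space of measure preserving flows is
\[\W=\{W\in\Prig:\ \langle W,S^h\rangle=0\text{ for every test function }h\}.\]
We denote by $W^e$ the orthogonal projection of $S^e$ on $\W$.
\end{dfn}

\begin{lemma}\label{lem:limit}
Let $F_L$ be forces of momentum $k$ whose velocity gradients $U_L$ are bounded and converge weakly to $U$. Then:
\begin{itemize}
\item[i)] $U$ has trace zero and curl free rows, and $U+U^T=0$ whenever $\omega\cap\B_a\neq\emptyset$;
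\item[ii)] if $T_L$ represents $F_L$ and converges weakly to $T$, then $U-T\perp\Prig$;
\item[iii)] $L^{-3}\E[F_L\cdot M\nabla\overline{\Gamma_{h,k}}]\to\langle U,S^h\rangle$ for every test function $h$.
\end{itemize}
\end{lemma}
\begin{proof}
The properties in i) hold for $\nabla u_{F_L}$. They pass to the limit when tested with local functions, because $k\to0$.

For ii), let $v=\curl\psi$ be as in the definition of $\PP_0$, and let $v_k=\curl(\ee^{\ii k\cdot y}\psi)$ on $\T_L$. The field $\mathsf Rv_k$ is admissible, so testing with its conjugate gives $\E[(U_L-T_L):\overline{\nabla\mathsf Rv_k(0)}]=0$. The second factor converges strongly to $\overline{\nabla\mathsf Rv(0)}$, and these elements are dense in $\Prig$.

For iii) we may suppose that $h$ is real and $\E h=0$. Put $u=u_{F_L}$. By translation invariance the quantity in iii) equals $\E\sum_x\nabla_xh\cdot u^\eta(x)$. If we subtract $u^\eta(0)$ from $u^\eta(x)$, it converges to $\langle U,S^h\rangle$ by \eqref{eq:Sh}. The subtracted term is, after an integration by parts,
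\[\E\sum_x\nabla_xh\cdot u^\eta(0)=-\ii L^{-3}\,\E\int\ee^{-\ii k\cdot y}\tau_yh\;k\cdot u^\eta(y)\dd y .\]
By Lemma \ref{lem:mix} ii), the coefficients of $\ee^{-\ii k\cdot y}\tau_yh$ in the orthonormal Fourier basis have bounded second moments, and by Parseval's identity the sum of these moments is $O(L^3)$. Since $\sum_{0<|q|\le1}|q|^{-2}\le CL^3$ for $q\in(2\pi/L)\Z^3$, the mean square of the $\dot H^{-1}$ norm of this field is $O(L^3)$. The subtracted term is thus $O(|k|)$.
\end{proof}

\begin{prop}\label{prop:sigma}
The limit in \eqref{eq:sigma} exists. Moreover $\sigma=\langle W^e,W^e\rangle$, and this number is positive and independent of $e$.
\end{prop}
\begin{proof}
The force $\be+\nabla\Gamma_h$ has momentum $0$ and is represented by $S^e_L+S^h$, which converges strongly. Its velocity gradient has mean zero. By Lemma \ref{lem:limit}, every weak limit is the projection $\Pi(S^e+S^h)$ on $\Prig$. Hence the energy per unit volume, which is $\E[U_L:(S^e_L+S^h)]$, converges to the squared norm of $\Pi(S^e+S^h)$. The infimum over $h$ is the squared distance of $\Pi S^e$ from the span of the $\Pi S^h$, that is, $\langle W^e,W^e\rangle$. It does not depend on $e$ because $\mu$ is isotropic. Finally $\sum_x\nabla_x\Gamma_h=0$, so $\sum_x|e+\nabla_x\Gamma_h|^2\ge N(\T_L)$, and Lemma \ref{lem:rigid} gives $\sigma\ge c\rho$.
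\end{proof}

\section{Local equilibrium estimates}

This section contains two estimates which use only the Gibbs measure and the bound $\mathcal E(g)\ge c\,\E\sum_x|\nabla_xg|^2$. Both rest on a Poincar\'e inequality in regions which contain few particles.

\subsection{A Poincar\'e inequality in sparse regions}

We partition $\R^3$ into cubic cells of side $d=2R+2$, one of which is centred at the origin. Two cells \emph{touch} if their closures meet. An \emph{animal} $\A$ is a finite union of cells which is connected through faces and contains the central cell. Its number of cells is $\#\A$, and $\A^+$ is the union of the cells touching $\A$. There are at most $C^n$ animals with $n$ cells. On the torus we only use animals such that $\A^+\subset Q_{L/4}$. Let
\[E_\A=\{N(\A^+\setminus\A)=0,\ N(\A)\le\#\A/100\}.\]

\begin{lemma}\label{lem:poinc}
There is a constant $C_1$, independent of $z$, with the following property. For every animal $\A$ and every smooth $g$ there is a function $g_\A$ of $N(\A)$ and $\omega\setminus\A^+$ such that
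\[\E\big[\one_{E_\A}|g-g_\A|^2\,\big|\,\F_{(\A^+)^c}\big]\le C_1^{\#\A}\,\E\Big[\sum_{x\in\omega\cap\A^+}|\nabla_xg|^2\,\Big|\,\F_{(\A^+)^c}\Big].\]
\end{lemma}
\begin{proof}
Let $n=\#\A$, and fix the outside configuration and $N\le n/100$. The set $\A'=\A+Q_R$ is at distance at least $R$ from $(\A^+)^c$. So it is enough to prove
\begin{equation}\label{eq:poinc}
\inf_{c\in\mathbb C}\int_{\A^N}|g-c|^2\ee^{-H}\le C^n\int_{(\A')^N}|\nabla g|^2\ee^{-H},
\end{equation}
where $H$ is the energy of the $N$ points. We integrate over unordered configurations.

A \emph{parking} $P$ is a set of $N$ cells of $\A$, no two of which touch. It is \emph{free} for $\omega$ if none of its cells touches an occupied cell. Since $81N\le n$, any two configurations have a common free parking, which can be chosen greedily. Let $g_P$ be the average of $g$ over the configurations with one point in each cell of $P$. There are at most $2^n$ parkings. Writing the variance as a double integral, we see that it suffices to bound $\int|g-g_P|^2\ee^{-H}$, over the configurations for which $P$ is free, by the right-hand side of \eqref{eq:poinc}. We may also fix the occupation numbers of the cells, for which there are at most $2^{n+N}$ choices.

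We bring the points to the parking one at a time, ordered by cells and lexicographically inside each cell. The travelling point $x$ follows a fixed path of cells in $\A$, with at most $n$ steps $\pm d\,e_i$, from its cell to its parking cell. To make room we use cracks. \emph{Opening the crack $j$} means moving every other point $x'$ continuously by $R\,{\rm sign}(x'_j-x_j)e_j$, and closing it is the reverse motion. A step in direction $i$ is made with exactly one crack $j\ne i$ open. When the crack has to change, we open the new one before closing the old one. We close the last crack after $x$ has arrived.

A crack does not decrease any distance, and while one is fully open the travelling point is at distance at least $R$ from all the others. Parked points do not interact when the cracks are closed. Since $w$ is nondecreasing, $\ee^{-H}$ never falls below its initial value. All points stay in $\A'$.

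At each instant the map from the initial to the current configuration is a piecewise translation. It is at most $N$-to-one: once the travelling point is identified, the cracks can be undone and the parked points can be sent back. The duration and the speed of the motion are polynomial in $n$. By the Cauchy--Schwarz inequality, the integral of $|g(\omega)-g(\omega_{\rm final})|^2\ee^{-H(\omega)}$ is therefore bounded by the right-hand side of \eqref{eq:poinc}. The Poincar\'e inequality in the product of the cells of $P$, where $H=0$, bounds the integral of $|g(\omega_{\rm final})-g_P|^2$ in the same way.
\end{proof}

Fix a bounded set, called the seed. An animal is \emph{good} for $\omega$ if it contains the seed, is invariant under the $48$ symmetries of the cube, and satisfies $N(\A^+\setminus\A)=0$ and $N(\A)+1\le\#\A/100$. Enumerate the animals by increasing size, let $\A^*$ be the first good one, and put $n^*=\#\A^*$. The event $\{\A^*=\A\}$ depends only on the total numbers of points in the orbits of cells under the symmetries. The event $\{n^*\ge n\}$ depends on $\B_{d(n+2)}$.

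\begin{lemma}\label{lem:tail}
There are $C_2$, independent of $z$ and of the seed, and $n_0$, depending on the seed, such that $\mu^\zeta(n^*\ge n)\le(C_2z^{\epsilon})^n$ for all $n\ge n_0$ and $\zeta\le z$, where $\epsilon=10^{-4}$.
\end{lemma}
\begin{proof}
Let $\mathcal N$ be the event that, for some animal $\A$ with $n$ cells, the symmetrization of $\A^+$ contains at least $\epsilon n$ points. The bound after \eqref{eq:GNZ} gives $\mu^\zeta(\mathcal N)\le(C_2z^\epsilon)^n$. We show that $n^*<n$ outside $\mathcal N$.

For large $n$ there is a centred cube $\mathcal S$ of cells which contains the seed and has $n/3\le\#\mathcal S\le n/2$. Mark a cell if its orbit contains a point. Add to $\mathcal S$ all the cells which touch a marked cell, and let $\A_0$ be the face-connected component of $\mathcal S$ in this union. It is symmetric, and it contains every marked cell that it touches. So $N(\A_0^+\setminus\A_0)=0$.

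If $\A_0$ had at least $n$ cells, we could choose an animal $\mathcal S\subset\A\subset\A_0$ with $n$ cells. Then $\A^+$ would contain at least $n/54$ marked cells, and its symmetrization at least $n/(54\cdot48)>\epsilon n$ points. Hence $\#\A_0<n$. Enlarging $\A_0$ to $n$ cells we get $N(\A_0)<\epsilon n$. As $\#\A_0\ge n/3$, the animal $\A_0$ is good.
\end{proof}

We choose $z_0$ so small that the factor $(C_2z^\epsilon)^{n/10}$ beats all the constants of the form $C^n$ below. These constants depend only on $w$.

\subsection{The shear stress}

The virial stress at $y$ is the symmetric matrix $\Sigma(y)=\tau_y\Sigma(0)$ given by
\[\Sigma(y)=\sum_{\{x,x'\}\subset\omega}\nabla V(x-x')\otimes(x-x')\int_0^1\eta\big(y-x'-s(x-x')\big)\dd s .\]
It depends on $\B_{R+1}(y)$, and for every field $v$
\begin{equation}\label{eq:virial}
\sum_{x\in\omega}\nabla_xH\cdot v^\eta(x)=\int\Sigma(y):\nabla v(y)\dd y .
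\end{equation}
By \eqref{eq:GNZ} and \eqref{eq:moment}, $\Sigma(y)$ has a bounded moment of order $5/2$ conditionally on the points outside any set containing $\B_{R+1}(y)$. The same is true if we condition in addition on $\F_A$ and remove from the sum the pairs contained in $A$.

The symmetric matrices with trace zero have a basis $A_1,\dots,A_5$ made of matrices $e_i\otimes e_j+e_j\otimes e_i$ and $e_i\otimes e_i-e_j\otimes e_j$ with $i\ne j$. Each of them changes sign under a reflection of the cube. Hence so does $\Sigma_j=\Sigma(0):A_j$ when $\omega$ is reflected.

\begin{prop}\label{prop:shear}
There is $s_0\ge R+2$ such that for $s_0\le s\le L/8$ we can write $\Sigma_j=\Sigma_j^s+Z_j^s$, where both terms depend on $\B_s$,
\begin{equation}\label{eq:Zs}
\E\big[|Z_j^s|^2\,\big|\,\F_{\B_s^c}\big]\le C\ee^{-cs},\qquad|Z_j^s|\le|\Sigma_j|,
\end{equation}
and for every smooth $g$
\begin{equation}\label{eq:Ss}
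\big|\E[g\,\Sigma_j^s\,|\,\F_{\B_s^c}]\big|^2\le C\,\E\Big[\sum_{x\in\omega}\ee^{-|x|}|\nabla_xg|^2\,\Big|\,\F_{\B_s^c}\Big].
\end{equation}
In particular $\Sigma_j^s$ has conditional mean zero.
\end{prop}
\begin{proof}
Take the central cell as the seed, and put $n_s=\lfloor s/(4d)\rfloor$ and $Z_j^s=\Sigma_j\one_{\{n^*\ge n_s\}}$. All expectations in this proof are conditional on $\F_{\B_s^c}$. By H\"older's inequality and Lemma \ref{lem:tail}, for $n\le n_s$ the $L^2$ norm of $\Sigma_j\one_{\{n^*\ge n\}}$ is at most $C(C_2z^\epsilon)^{n/10}$ if $n\ge n_0$, and at most $C$ otherwise. This gives \eqref{eq:Zs}.

Now $\Sigma_j^s$ is the sum of $\Sigma_j\one_{\{\A^*=\A\}}$ over the symmetric animals with $\#\A<n_s$. On $E_\A$, reflect the points inside $\A$ and leave the others fixed. This preserves the Gibbs measure, the function $g_\A$ and the event $\{\A^*=\A\}$, and for a suitable reflection it changes the sign of $\Sigma_j$. Therefore
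\[\E[g\,\Sigma_j\one_{\{\A^*=\A\}}]=\E[(g-g_\A)\Sigma_j\one_{\{\A^*=\A\}}].\]
We apply the Cauchy--Schwarz inequality and Lemma \ref{lem:poinc}, and sum over $\A$. Since $\A^+\subset\B_{d(\#\A+2)}$, the series is bounded as in \eqref{eq:Ss} when $z_0$ is small.
\end{proof}

\subsection{The Boltzmann--Gibbs principle}

\begin{dfn}
A sequence $g=g_L$ of functions of momentum $k$ in the domain of $\mathcal E$ is \emph{slow} if
\[\|g\|^2\le CL^5,\qquad\mathcal E(g)\le CL^3,\qquad\E g=0,\qquad\E\Big[g\sum_{x\in\omega}\ee^{-\ii k\cdot x}\Big]=0 .\]
\end{dfn}

The first two bounds are those of $L\sum_x\ee^{\ii k\cdot x}$, and the last condition removes this mode. The next statement is a version of the principle of Brox and Rost \cite{BR}.

\begin{prop}\label{prop:BG}
If $g$ is slow and smooth, then $\E[gf_y]=o(L)$, uniformly over any uniformly quasi-local family $f_y$.
\end{prop}
\begin{proof}
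We have $\E[g\,\tau_yf]=\ee^{\ii k\cdot y}\E[gf]$. Averaging over $y$ and using $\E g=0$, we obtain for $f$ depending on $\B_m$
\begin{equation}\label{eq:apriori}
|\E[gf]|\le CL\Big(\int|\Cov(f,\tau_yf)|\dd y\Big)^{1/2}\le CLm^3\|f\|_\infty .
\end{equation}
By a telescopic sum it suffices to treat, for fixed $m$, functions $f$ which depend on $\B_m$ and satisfy $|f|\le1$. All the estimates below are uniform in such $f$. We also note that $\E\sum_{x\in\omega\cap A}|\nabla_xg|^2\le C|A|$ for every $A$, by translation invariance.

\emph{Step 1: moving one particle.} Let $\Phi(x,\omega)$ be bounded, vanish for $x$ outside a fixed ball, and depend on that ball. Put
\[\Phi^+=\sum_{x\in\omega}\Phi(x,\omega\setminus x),\qquad\Phi^-=\int\lambda(x,\omega)\Phi(x,\omega)\dd x,\qquad\alpha=\E\Phi^+=\E\Phi^- .\]
Define $\eta^\pm$ in the same way from $\eta(x)$; their mean is $\rho_L$. For a fixed $y$ far from the ball, \eqref{eq:GNZ} gives
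\begin{multline}\label{eq:move}
\E\big[g(\Phi^+\tau_y\eta^--\Phi^-\tau_y\eta^+)\big]\\
=\E\iint\lambda(x,\omega)\lambda(x',\omega)\Phi(x,\omega)\eta(x'-y)\big(g(\omega\cup x)-g(\omega\cup x')\big)\dd x\dd x' .
\end{multline}
Choose a seed containing all the relevant $x$ and $x'$. On $\{\A^*=\A\}$ both $\omega\cup x$ and $\omega\cup x'$ belong to $E_\A$, and $g_\A$ takes the same value on them. By the Cauchy--Schwarz inequality, \eqref{eq:GNZ} and Lemma \ref{lem:poinc}, an animal with $n$ cells contributes at most $C_y\,n^2C_1^{n/2}\mu_L(n^*\ge n)^{1/2}$. By Lemma \ref{lem:tail} the sum over the animals with $n<\sqrt L$ is bounded. The event $\{n^*\ge\sqrt L\}$ contributes at most $C\ee^{-c\sqrt L}\|g\|$. So \eqref{eq:move} is $O(1)$ for fixed $y$.

\emph{Step 2: adding one particle.} We claim that
\begin{equation}\label{eq:add}
\E[g(\Phi^+-\Phi^-)]=\kappa_L\,\alpha+o(L),\qquad\kappa_L=\rho_L^{-1}\E[g(\eta^+-\eta^-)]=O(L).
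\end{equation}
Denoting centred functions by a tilde, we have
\[\Phi^+\tau_y\eta^--\Phi^-\tau_y\eta^+=\rho_L(\Phi^+-\Phi^-)-\alpha\,\tau_y(\eta^+-\eta^-)+\tilde\Phi^+\tau_y\tilde\eta^--\tilde\Phi^-\tau_y\tilde\eta^+ .\]
Average this identity over $y_j=jJe_1$, $1\le j\le J$, with $J$ large and fixed. In view of Step 1 and \eqref{eq:apriori}, it is enough to show that $\Psi=J^{-1}\sum_jf_1\tau_{y_j}f_2$, with $f_1,f_2$ bounded, local and centred, satisfies
\[\int|\Cov(\Psi,\tau_y\Psi)|\dd y\le C/J+CJ^6\ee^{-cJ}.\]
We expand the covariance as a sum over $j,j'$ and use Lemma \ref{lem:mix} i). Each term with $j=j'$ has a bounded integral. If $j\ne j'$, then among the four points $0,y_j,y,y+y_{j'}$ one of the first two is at distance at least $J/3$ from the other three. The covariance is then $O(\ee^{-cJ})$, and it is $O(\ee^{-c|y|})$ for $|y|\ge3J^2$. Letting $L\to\infty$ and then $J\to\infty$ proves \eqref{eq:add}.

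\emph{Step 3: general functions.} Let $\Lambda=\B_{m+s}$ and $f'=f-\E[f|\F_{\Lambda^c}]$. We show that $f'=\Phi^+-\Phi^-$ for a bounded local $\Phi$. Put $\Lambda_x=\{x'\in\Lambda:x'_1\ge x_1\}$. For any function $G$ we have $\E[Gf']=\E[(G(\omega)-G(\omega\setminus\Lambda))f']$. Add the points of $\omega\cap\Lambda$ in the order of their first coordinate and apply \eqref{eq:GNZ}. This gives
\begin{align*}
\E[Gf']&=\int_\Lambda\E\Big[\lambda(x,\omega)\big(G((\omega\setminus\Lambda_x)\cup x)-G(\omega\setminus\Lambda_x)\big)f'(\omega\cup x)\Big]\dd x\\
&=\int_\Lambda\E\big[\lambda(x,\omega)\big(G(\omega\cup x)-G(\omega)\big)\Phi(x,\omega)\big]\dd x=\E[G(\Phi^+-\Phi^-)],
\end{align*}
where, for $x\in\Lambda$,
\[\Phi(x,\omega)=\one_{\{\omega\cap\Lambda_x=\emptyset\}}\sum_{n\ge0}\frac{z^n}{n!}\int_{\Lambda_x^n}f'(\omega\cup x\cup\mathbf y)\,\ee^{H(\omega\cup x)-H(\omega\cup x\cup\mathbf y)}\dd\mathbf y .\]
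Indeed $|\Phi|\le2\ee^{z|\Lambda|}$. Taking $G=N=N(\T_L)$ shows that $\alpha=\Cov(N,f')$.

The function $f-f'-\E f$ depends on $\B_{m+s+R}$, and by Theorem \ref{thm:SSM} it is $O(\ee^{-cs})$. We use \eqref{eq:add} for $f'$ and \eqref{eq:apriori} for this remainder, and we let $s\to\infty$ after $L$. The result is
\[\E[gf]=\kappa_L\Cov(N,f)+o(L).\]
For $f=\eta^+$ the left-hand side vanishes, because $g$ is slow, while $\Cov(N,\eta^+)\to\chi>0$. Hence $\kappa_L=o(L)$, and the proof is complete.
\end{proof}

\section{Convergence of the fluid velocity}

The purpose of this section is to prove the following result, which takes the place of the characterization of closed forms.

\begin{prop}\label{prop:main}
Let $g$ be slow. Every weak limit $U$ of the velocity gradients of $\nabla g$ is orthogonal to $\W$.
\end{prop}

Smooth functions are dense in the domain of $\mathcal E$. They remain smooth when we project them on momentum $k$ and impose the two orthogonality conditions. So we may assume that $g$ is smooth. By Lemma \ref{lem:rigid}, $\nabla g$ is represented by a bounded sequence $T_L$, and along a subsequence $T_L$ converges weakly to some $T$. By Lemma \ref{lem:limit} ii), we have to show that $T\perp\W$.

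\subsection{Localization}

Let $\ell=L/(16(1+|p|))$ and $\F_r=\F_{Q_r}$. For a bounded function $f$ and a configuration $\omega'\subset Q_r$, let $f_r(\omega')$ be the integral of $f$ with respect to the Gibbs measure in $\T_L\setminus Q_r$ with boundary condition $\omega'$. Then $r\mapsto f_r(\omega\cap Q_r)$ is a right continuous version of the martingale $\E[f|\F_r]$. For a point $y$ put $r=|y|_\infty$ and $\omega'=\omega\cap{\rm int}\,Q_r$, and define
\[\partial_yf=f_r(\omega'\cup y)-f_r(\omega'),\qquad\lambda_y=\E[\lambda(y,\omega)|\F_r],\qquad\nu(y)=\nabla|y|_\infty .\]
We set $\partial_yf=0$ if $\omega'\cup y$ is not a configuration, in which case $\lambda_y=0$. The explicit form of the Gibbs measure shows that
\begin{equation}\label{eq:palm}
\E[\lambda(y,\omega)f(\omega\cup y)|\F_r]=\lambda_y\,(f_r+\partial_yf).
\end{equation}
The jumps of the martingale are the $\partial_xf$ with $x\in\omega$. Hence, also when $f$ takes values in a Hilbert space,
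\begin{equation}\label{eq:jumps}
\int_{Q_{2\ell}}\E\big[\lambda_y|\partial_yf|^2\big]\dd y=\E\sum_{x\in\omega\cap Q_{2\ell}}|\partial_xf|^2\le\E|f|^2 .
\end{equation}

The function $g_r(\omega')$ is smooth in the points of $\omega'$ and continuous in $r$. Therefore
\[G(\omega)=\avr g_r(\omega\cap Q_r)\dd r\]
is a test function, which depends on $Q_{2\ell}$. For a bounded random element $\xi$ of $\HH$ we set
\[\I(\xi)=\E\sum_{x\in\omega}\nabla_xG\cdot\xi^\eta(x),\qquad[\xi]^2=\E\int|\nabla\xi|^2,\qquad\xi_r=\E[\xi|\F_r].\]

\begin{lemma}\label{lem:identity}
We have $\I(\xi)=\I_1-\I_2-\I_3$, where
\begin{align*}
\I_1&=\avr\E\int\ee^{\ii k\cdot y}\tau_yT_L:\nabla\xi_r(y)\dd y\dd r,\\
\I_2&=\avr\E\int\nabla\xi_r(y):\Cov\big(g,\Sigma(y)\,\big|\,\F_r\big)\dd y\dd r,\\
\I_3&=\frac1\ell\int_{Q_{2\ell}\setminus Q_\ell}\E\big[\lambda_y\,\partial_yg\;\nu(y)\cdot(\partial_y\xi)^\eta(y)\big]\dd y .
\end{align*}
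\end{lemma}
\begin{proof}
Differentiating $G$ with respect to a point $x$ gives
\begin{equation}\label{eq:gradG}
\nabla_xG=\avr\one_{\{x\in Q_r\}}\nabla_xg_r\dd r-\frac1\ell\one_{\{x\in Q_{2\ell}\setminus Q_\ell\}}\,\nu(x)\,\partial_xg .
\end{equation}
In the contribution of the first term to $\I(\xi)$ we can replace $\xi^\eta$ by $b=\xi_r^\eta$, which is $\F_r$-measurable and divergence free. Write $\tilde g=g-g_r$. For $x\in Q_r$ we have $\nabla_xg_r=\E[\nabla_xg-\tilde g\nabla_xH|\F_r]$. For the points outside $Q_r$, formula \eqref{eq:GNZ}, the divergence theorem and \eqref{eq:palm} give
\begin{align*}
\E\Big[\sum_{x\in\omega\setminus Q_r}(\nabla_xg-\tilde g\nabla_xH)\cdot b(x)\Big|\F_r\Big]
&=\E\Big[\int_{Q_r^c}\Div_y\big(\lambda(y,\omega)(g(\omega\cup y)-g_r)b(y)\big)\dd y\Big|\F_r\Big]\\
&=-\int_{\partial Q_r}\lambda_y\,\partial_yg\;\nu\cdot b .
\end{align*}
Adding the two identities, we obtain
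\[\sum_{x\in\omega\cap Q_r}\nabla_xg_r\cdot b(x)=\E\Big[\sum_{x\in\omega}(\nabla_xg-\tilde g\nabla_xH)\cdot b(x)\Big|\F_r\Big]+\int_{\partial Q_r}\lambda_y\,\partial_yg\;\nu\cdot b .\]
By the definition of $T_L$ and by \eqref{eq:virial}, the first term on the right produces $\I_1-\I_2$.

By \eqref{eq:GNZ} and \eqref{eq:palm}, the second term of \eqref{eq:gradG} contributes
\[-\frac1\ell\int_{Q_{2\ell}\setminus Q_\ell}\E\Big[\lambda_y\,\partial_yg\;\nu(y)\cdot\big(\xi_{|y|_\infty}+\partial_y\xi\big)^\eta(y)\Big]\dd y .\]
The part containing $\xi_{|y|_\infty}$ cancels the surface integrals above, by the coarea formula. What remains is $-\I_3$.
\end{proof}

The cancellation at the end of this proof removes the only terms in which the velocity itself appears.

\subsection{Estimate of the boundary terms}

\begin{lemma}\label{lem:bounds}
\begin{itemize}
\item[i)] For every $\xi$ we have $|\I(\xi)|\le CL^{3/2}[\xi]$.
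\item[ii)] If $W=\nabla v(0)\in\PP_0$ is fixed, then $L^{-3}\I(v)\to c_p\,\E_\mu[T:W]$, where $c_p\ne0$ depends only on $p$.
\end{itemize}
\end{lemma}
\begin{proof}
In ii) the field $v$ is local and is a curl, so it defines a bounded random element of $\HH$. It satisfies $[v]\le CL^{3/2}$ and $\E W=0$. Thus $\nabla v_r(y)=\tau_yW$ when $y$ is inside $Q_r$ and farther from its boundary than the range of $W$. By Theorem \ref{thm:SSM},
\begin{equation}\label{eq:decay}
|\nabla v_r(y)|\le C\ee^{-c(|y|_\infty-r)_+}.
\end{equation}
We prove i) and ii) together, term by term.

\emph{The term $\I_1$.} The bound in i) follows from the Cauchy--Schwarz inequality. For $\xi=v$, the properties just listed give
\[\I_1=\E[T_L:W]\;\avr\int_{Q_r}\ee^{\ii k\cdot y}\dd y\dd r+O(L^2).\]
The averaged integral equals $c_pL^3$. Its real part is positive, because $|k\cdot y|<\pi/2$ on $Q_{2\ell}$. It remains to bound $\I_2$ and $\I_3$ as in i), and to show that they are $o(L^3)$ for $\xi=v$.

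\emph{The term $\I_3$.} The Sobolev inequality $\|u\|_{L^6}\le C\|\nabla u\|_{L^2}$ holds on $\HH$ with a constant independent of $L$. Hence $\|u^\eta\|_\infty\le C\|\nabla u\|_{L^2}$. We apply this to $u=\partial_y\xi$, and then use \eqref{eq:jumps} for $g$ and for the $\HH$-valued function $\xi$. This gives
\[|\I_3|\le C\ell^{-1}\|g\|\,[\xi]\le CL^{3/2}[\xi].\]
For $\xi=v$, the functions $\phi_y=\nu(y)\cdot(\partial_yv)^\eta(y)$ and $\lambda_y$ are uniformly quasi-local, and they depend only on the points $x$ with $|x|_\infty<|y|_\infty$. Let $\Lambda$ be the intersection of a unit cube with $Q_{2\ell}\setminus Q_\ell$. By \eqref{eq:GNZ} and \eqref{eq:palm},
\[\int_\Lambda\E[\lambda_y\,\partial_yg\;\phi_y]\dd y=\E\Big[g\Big(\sum_{x\in\omega\cap\Lambda}\phi_x-\int_\Lambda\lambda_y\phi_y\dd y\Big)\Big].\]
This is $o(L)$ uniformly in $\Lambda$, by Proposition \ref{prop:BG}. Summing over the cubes we get $\I_3=o(L^3)$.

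\emph{The term $\I_2$.} As $\Sigma$ is symmetric and $\xi_r$ is divergence free, $\nabla\xi_r(y):\Sigma(y)=\sum_jb_j(y)\tau_y\Sigma_j$, where the $b_j(y)$ are fixed linear functions of $\nabla\xi_r(y)$. We treat one index $j$ and drop it. Points with $|y|_\infty<r-R-1$ do not contribute. Taking $s_0$ to be an integer, we split the other points as follows.
\begin{itemize}
\item In the first layer $\Lambda_{s_0-1}=\{r-R-1\le|y|_\infty\le r+s_0\}$, let $Z_y$ be $\tau_y\Sigma$ with the pairs contained in $Q_r$ removed. This does not change the conditional covariance.
\item In $\Lambda_s=\{r+s<|y|_\infty\le r+s+1\}$, for integers $s_0\le s<\lfloor\ell\rfloor$, write $\tau_y\Sigma=\tau_y\Sigma^s+Z_y$ as in Proposition \ref{prop:shear}.
\item For $|y|_\infty>r+\lfloor\ell\rfloor$ use the same decomposition with $s=\lfloor\ell\rfloor$.
\end{itemize}
In the last two cases $\B_s(y)$ does not meet $Q_r$. By \eqref{eq:Ss}, the terms $\tau_y\Sigma^s$ contribute for each $r$ at most
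\[C\Big(\E\int_{Q_r^c}|\nabla\xi_r|^2\Big)^{1/2}\Big(\E\sum_{x\in\omega}|\nabla_xg|^2\Big)^{1/2}.\]
This is at most $CL^{3/2}[\xi]$, and for $\xi=v$ it is $O(L^{5/2})$ by \eqref{eq:decay}. In the last region the terms $Z_y$ contribute $O(\ee^{-cL}[\xi])$, by \eqref{eq:Zs}.

Let $\I_{2,s}$ be the contribution of the $Z_y$ with $y\in\Lambda_s$. They depend on $Q_{r+2s+1}$, so in the covariance we may replace $g$ by $g_{r+2s+1}-g_r$. We apply Lemma \ref{lem:mix} ii) conditionally on $\F_r$, with $\gamma=\gamma_s=C\ee^{-cs}$, and obtain
\begin{equation}\label{eq:layer}
\begin{split}
|\I_{2,s}|&\le Cs^3\gamma_s\Big(\avr\|g_{r+2s+1}-g_r\|^2\dd r\Big)^{1/2}\Big(\avr\E\int_{\Lambda_s}|\nabla\xi|^2\dd y\dd r\Big)^{1/2}\\
&\le Cs^3\gamma_s\Big(\frac s\ell\Big)^{1/2}\|g\|\;\ell^{-1/2}[\xi]\le Cs^4\gamma_sL^{3/2}[\xi].
\end{split}
\end{equation}
In the second line we used the orthogonality of martingale increments. Summing over $s$ completes the proof of i).

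For ii), it is now enough to show that $\I_{2,s}=o(L^3)$ for each fixed $s$. The $Z_y$ have bounded conditional moments of order $5/2$. Hence $Z_y\one_{\{|Z_y|>K\}}$ satisfies the hypothesis of Lemma \ref{lem:mix} ii) with $\gamma=CK^{-1/4}$, and by the argument of \eqref{eq:layer} its contribution is at most $C_sK^{-1/4}L^3$. For the bounded part $Z'_y$, the integrand is
\[\E\big[g\;b(y)\big(Z'_y-\E[Z'_y|\F_r]\big)\big].\]
The functions multiplying $g$ are uniformly quasi-local, so this is $o(L)$ by Proposition \ref{prop:BG}. The layer has volume $O(L^2)$. We conclude by letting $L\to\infty$ and then $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Consider the continuous linear functional $\mathcal J_L(W)=L^{-3}\E_\mu[S^G:W]$ on $\PP$. It vanishes on $\W$, because $G$ is a test function and $\W$ is stable under conjugation.

Let $W=\nabla v(0)\in\PP_0$. Since $v$ is stationary and divergence free, $\E_\mu[\sum_x\nabla_xG\cdot v(y)]=0$ for every $y$. Indeed, up to a sign this is the divergence at $y'=0$ of $y'\mapsto\E_\mu[\tau_{y'}G\;v(y)]=\E_\mu[G\,v(y-y')]$. Therefore \eqref{eq:Sh} gives
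\begin{equation}\label{eq:J}
L^3\mathcal J_L(W)=\E_\mu\sum_x\nabla_xG\cdot v^\eta(x)=\E_\mu\sum_x\nabla_xG\cdot\bar v^\eta(x),
\end{equation}
where $\bar v$ is $v$ minus its average on $Q_{4\ell}$.

By a cut-off, Bogovskii's theorem and Poincar\'e's inequality, there is a divergence free field $v'\in H^1_0(Q_{4\ell})$ which equals $\bar v$ on $Q_{3\ell}$ and satisfies $\int|\nabla v'|^2\le C\int_{Q_{4\ell}}|\nabla v|^2$. Put $\xi=\varrho_L\,\E_\mu[v'|\F_{Q_{L/4}}]$. Under $\mu_L$ this is a bounded random element of $\HH$, and \eqref{eq:J} equals $\I(\xi)$. By Lemma \ref{lem:bounds} i),
\[|\mathcal J_L(W)|\le C\langle W,W\rangle^{1/2},\]
with $C$ independent of $L$ and $W$. By density this bound holds on all of $\PP$.

For fixed $W\in\PP_0$ and large $L$, the middle term of \eqref{eq:J} is also $\I(\varrho_Lv)$. By Lemma \ref{lem:mix} iv) and Lemma \ref{lem:bounds}, $\mathcal J_L(W)\to c_p\E_\mu[T:W]$. The uniform bound extends this convergence to every $W\in\PP$. Since $\mathcal J_L=0$ on $\W$ and $c_p\ne0$, we conclude that $T\perp\W$.
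\end{proof}

\subsection{Identification of the limit}

For $W\in L^2(\mu)$ we write $W^{\rm odd}(\omega)=\frac12(W(\omega)-W(-\omega))$.

\begin{prop}\label{prop:hom}
Let $F_L=c_L\be_k+\nabla g_L$, where $g_L$ is slow and $c_L\to c_\infty$. Suppose that there is a sequence $\varepsilon_L\to0$ such that
\begin{equation}\label{eq:harm}
|\E[F_L\cdot M\nabla\overline f]|\le\varepsilon_LL^{3/2}\|f\|\qquad\text{for all $f$ in the domain of $\mathcal E$}.
\end{equation}
Then every weak limit $U$ of the velocity gradients of $F_L$ satisfies $U^{\rm odd}=c_\infty W^e$, and
\[L^{-3}\E[F_L\cdot M\overline{\be_k}]\to c_\infty\sigma .\]
\end{prop}
\begin{proof}
By Lemma \ref{lem:limit} ii) applied to $\be_k$, and by Proposition \ref{prop:main}, the projection of $U$ on $\W$ is $c_\infty W^e$. For a centred test function $h$ we have $\|\Gamma_{h,k}\|\le CL^{3/2}$. So \eqref{eq:harm} and Lemma \ref{lem:limit} iii) give $U\perp S^h$ for all $h$.

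The map $\omega\mapsto-\omega$ preserves $\mu$, the properties in Lemma \ref{lem:limit} i) and the family of the $S^h$, and it changes the sign of $S^e$. An odd element has mean zero. Hence $U^{\rm odd}\in\W$, the element $W^e$ is odd, and $U^{\rm odd}=c_\infty W^e$. Finally, along the subsequence,
\[L^{-3}\E[F_L\cdot M\overline{\be_k}]=\E[U_L:\overline{S^e_L}]\to\langle U,S^e\rangle=\langle U^{\rm odd},S^e\rangle=c_\infty\sigma .\]
The limit does not depend on the subsequence.
\end{proof}

\section{Convergence of the dynamics}

We now deduce the two main theorems from Proposition \ref{prop:hom}.

\subsection{The Green--Kubo formula}

\begin{proof}[Proof of Theorem \ref{thm:sigma}]
The first statement is Proposition \ref{prop:sigma}. The drift of $\Xi$ is $j=\ee^H\Div(\ee^{-H}M\be)$. It belongs to $L^2(\mu_L)$ and satisfies $\E[j\overline f]=-\E[\be\cdot M\nabla\overline f]$. Consequently the spectral measure $\mathfrak m$ of $j$ for $-\mathcal L$ satisfies
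\[\int\theta^{-1}\mathfrak m(\mathrm d\theta)\le\E[\be\cdot M\be]\le CL^3 .\]
Put $g_t=\int_0^tP_sj\dd s$. By the spectral theorem,
\[\|g_t\|^2\le CtL^3,\qquad\mathcal E(g_t)\le CL^3,\qquad\|P_tj\|^2\le CL^3/t .\]
The function $g_t$ is translation invariant and orthogonal to all functions of the particle number. So it is slow, with $p=0$, when $t=O(L^2)$. Moreover $\E[(\be+\nabla g_t)\cdot M\nabla\overline f]=-\E[P_tj\,\overline f]$, which gives \eqref{eq:harm} when $t\to\infty$. By Proposition \ref{prop:hom}, for such times
\[\sigma_L(t):=L^{-3}\E[(\be+\nabla g_t)\cdot M\be]\to\sigma,\]
and $\sigma_L$ is bounded uniformly in $L$ and $t$.

We finish with the argument of \cite{DFGW}. Under time reversal $\Xi_t$ is odd and $\int_0^tj(X_s)\dd s$ is even, so they are orthogonal. Their difference is a martingale with variance $2t\,\E[\be\cdot M\be]$. Hence
\[\frac{\E\,\Xi_t^2}{2tL^3}=\frac1{L^3}\Big(\E[\be\cdot M\be]-\frac1t\int_0^t\E[jg_s]\dd s\Big)=\int_0^1\sigma_L(st)\dd s,\]
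and dominated convergence applies.
\end{proof}

\subsection{Convergence of the density field on the path space}

\begin{proof}[Proof of Theorem \ref{thm:OU}]
Fix $p\ne0$, and put $\theta_p=4\pi^2D|p|^2$ and $A=(\ii|k|)^{-1}\sum_x\ee^{\ii k\cdot x}$. Then $\nabla A=\be_k$, $\mathcal E(A)\le CL^3$ and $\|A\|^2=(\chi+o(1))L^3/|k|^2$.

\emph{Step 1: the two-point function.} Let $f_t=P_{L^2t}A$ and $c_L(t)=\E[f_t\overline A]/\|A\|^2\in[0,1]$. For fixed $t>0$ the function $f_t-c_L(t)A$ is slow. Also $\|\mathcal Lf_t\|\le\|A\|/(L^2t)=O(L^{1/2})$, so $\nabla f_t$ satisfies \eqref{eq:harm}. Applying Proposition \ref{prop:hom} along subsequences on which $c_L(t)$ converges, we get
\[L^{-3}\mathcal E(f_t,A)-\sigma c_L(t)\to0 .\]
Since $c_L'(t)=-L^2\mathcal E(f_t,A)/\|A\|^2$, this means that $c_L'+\theta_pc_L\to0$ pointwise, and this expression is uniformly bounded. As $c_L(0)=1$, we obtain $c_L(t)\to\ee^{-\theta_pt}$, which is \eqref{eq:ISF}.

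\emph{Step 2: an approximate eigenfunction.} Let $Y_p=\ii|k|L^{-3/2}A$, so that $Y^L_t(p)=Y_p(X_{L^2t})$. By \eqref{eq:ISF}, the spectral measure of $Y_p$ for $-L^2\mathcal L$ converges weakly to $\chi\delta_{\theta_p}$. Hence $\varphi_p=\ee^{\theta_p}P_{L^2}Y_p$ satisfies
\begin{equation}\label{eq:eigen}
\|\varphi_p-Y_p\|\to0,\qquad\|L^2\mathcal L\varphi_p+\theta_p\varphi_p\|\to0 .
\end{equation}
Let $U_{L,p}$ be the velocity gradient of $\ee^{\theta_p}\nabla f_1$. By Step 1,
\[\|U_{L,p}\|^2=\ee^{2\theta_p}L^{-3}\mathcal E(f_2,A)\to\sigma .\]
By Proposition \ref{prop:hom}, the odd part of any weak limit of $U_{L,p}$ is $W^e$, whose squared norm is already $\sigma$. Thus $U_{L,p}$ converges strongly to $W^e$.

\emph{Step 3: finite-dimensional distributions.} Let $\mathcal M^p$ be the continuous martingale part of $\varphi_p(X_{L^2t})$. We have $\overline{\mathcal M^p}=\mathcal M^{-p}$. The bracket of $\mathcal M^p$ and $\overline{\mathcal M^{p'}}$ is the time integral of the stationary function
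\[2L^2\,\nabla\varphi_p\cdot M\nabla\overline{\varphi_{p'}}=8\pi^2|p||p'|\;\frac1{L^3}\int_{\T_L}\ee^{\ii(k-k')\cdot y}\,\tau_y\big(U_{L,p}:\overline{U_{L,p'}}\big)\dd y .\]
By strong convergence we may replace the velocity gradients by bounded local functions, with an error which is small in $L^1(\mu_L)$. Lemma \ref{lem:mix} ii) then shows that the right-hand side converges in $L^1(\mu_L)$ to $8\pi^2|p|^2\sigma\one_{\{p=p'\}}$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, the $\mathcal M^p$ converge jointly to Brownian motions with these brackets.

Extend the stationary process to negative times. By \eqref{eq:eigen}, for fixed $t_0>0$ and $t\ge0$,
\[Y^L_t(p)=\int_{-t_0}^t\ee^{-\theta_p(t-s)}\dd\mathcal M^p_s+\ee^{-\theta_p(t+t_0)}Y^L_{-t_0}(p)+o(1)\quad\text{in }L^2 .\]
Letting $L\to\infty$ and then $t_0\to\infty$ gives the finite-dimensional distributions of the stationary Ornstein--Uhlenbeck process in the statement.

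\emph{Step 4: tightness.} By the Lyons--Zheng decomposition \cite[Section 5.7]{FOT}, $Y^L_t(p)-Y^L_0(p)$ is half the difference of an increment of a forward martingale and an increment of a backward martingale. Their brackets have the stationary density
\[2L^2\,\nabla Y_p\cdot M\nabla\overline{Y_p}\le8\pi^2|p|^2\frac1{L^3}\int_{\T_L}\tau_y|S^e_L|^2\dd y .\]
For fixed $p$ the right-hand side is uniformly integrable, because $S^e_L$ converges strongly. So the brackets are tight in the space of continuous paths, and then so are the martingales \cite[Theorem VI.4.13]{JS}. Since $\|S^e_L\|$ is bounded uniformly in $p$ and $L$, Doob's inequality also gives $\E\sup_{t\le t_1}|Y^L_t(p)|^2\le C|p|^2$. The series $\sum_{p\ne0}|p|^{2-2s}$ converges for $s>5/2$, and tightness in $C([0,t_1];H^{-s})$ follows.
\end{proof}

\section{On the dilute limit and the range of the results}

\subsection{The Stokes--Einstein value}

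\begin{proof}[Proof of Proposition \ref{prop:dilute}]
Since $\chi$ and $\rho$ are $z+O(z^2)$, we have to show that $\sigma/z\to1/(6\pi a)$.

By Proposition \ref{prop:sigma}, $\sigma$ is at most the squared norm of the projection of $S^e$ on $\PP$. By Lemma \ref{lem:mix} iii) the spectral density of the point process is $z+O(z^2)$, uniformly in the frequency. Hence
\[\sigma\le\big(z+O(z^2)\big)\int\frac{|\hat\eta(q)|^2}{|q|^2}\Big(1-\frac{(e\cdot q)^2}{|q|^2}\Big)\frac{\mathrm dq}{(2\pi)^3}
=\big(z+O(z^2)\big)\,\frac23\iint\frac{\eta(x)\eta(y)}{4\pi|x-y|}\dd x\dd y .\]
Formula \eqref{eq:sigma} does not involve $\eta$. When $\eta$ concentrates on the sphere of radius $a$, the last factor, together with $2/3$, tends to $1/(6\pi a)$.

For the lower bound let $m(r)$ be the mobility of a sphere at the centre of a no-slip container $\B_r$. By Stokes' law $m(r)\to1/(6\pi a)$ as $r\to\infty$. Fix $r\ge1$. Put $m_x=m(r)$ if there is no other point within distance $2r$ of $x$, and $m_x=m(1/2)$ otherwise. Testing with flows supported in disjoint balls gives $F\cdot MF\ge\sum_xm_x|F_x|^2$ for real $F$. For $F=\be+\nabla\Gamma_h$ we have $\sum_xe\cdot F_x=N(\T_L)$. The Cauchy--Schwarz inequality then yields
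\[\rho^2\le\sigma\big(\rho/m(r)+Cr^3z^2\big).\]
We let $z\to0$ and then $r\to\infty$.
\end{proof}

\subsection{Limitations}

\begin{rmk}
Our results concern the stationary dynamics at small activity. The smallness is used for spatial mixing and for Lemma \ref{lem:tail}; no expansion of the mobility matrix is made. The condition $a<1/2$ keeps a gap between the spheres. It gives the uniform constants of Lemma \ref{lem:rigid}, and it excludes the lubrication singularities of spheres which may touch. We do not treat that case, and we do not compute the first correction to Proposition \ref{prop:dilute} predicted in \cite{Bat76}. We also make no claim about the nonlinear evolution of density profiles with an amplitude of order one.
\end{rmk}

\end{document}
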